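\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\lat}{\mathrm{lat}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Lattice fermions in high dimension. Non-equilibrium evolution and the dynamical mean-field limit}
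\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\A$ be the algebra of spin-$\frac12$ fermions on $\Z^d$. The Hubbard dynamics is an evolution on $\A$ in which particles hop over the lattice and interact when they share a site. We prove that non-equilibrium dynamical mean-field theory describes this evolution exactly as $d\to\infty$. The result holds for every coupling constant, on every bounded time interval, and for all quasi-free initial states which are gauge invariant and have the symmetries of the lattice. We also show that the mean-field equation has a unique global solution. For nearest-neighbour hopping and the N\'eel initial state, the error is $O(1/d)$.
\end{abstract}

\section{Introduction}

Let $c_{x\sigma}$, $x\in\Z^d$, $\sigma\in\{\uparrow,\downarrow\}$, be fermionic annihilation operators, and let $n_{x\sigma}=c_{x\sigma}^*c_{x\sigma}$. The Hubbard model has the (informal) Hamiltonian
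\begin{equation}\label{H}
H=-\frac1{\sqrt{2d}}\sum_{|x-y|=1}\sum_\sigma c_{x\sigma}^*c_{y\sigma}+U\sum_x n_{x\uparrow}n_{x\downarrow}.
\end{equation}
The factor $(2d)^{-1/2}$ was introduced by Metzner and Vollhardt \cite{MV}. In the free case $U=0$, it makes the distribution of one-particle energies converge to the standard Gaussian law as $d\to\infty$.

For $U\ne0$, it was observed in \cite{MV,MH} that each term of the perturbation series for the self-energy becomes local in this limit. Georges and Kotliar \cite{GK} and Jarrell \cite{J} recognized the limiting series as that of a single interacting site in a self-consistent Gaussian bath; for the Falicov--Kimball model, see the earlier paper \cite{BM}. The resulting dynamical mean-field theory (DMFT) is one of the main tools in the physics of strongly correlated electrons \cite{GKKR}. Its non-equilibrium version was proposed in \cite{SM,FTZ} and is reviewed in \cite{Aoki}.

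Both versions rest on the claim that DMFT is exact for $d=\infty$. The arguments for this claim take the limit term by term in an expansion whose remainder is not estimated. We know of no proof of it for \eqref{H}, even for small $U$ or short times. The closest rigorous result known to us is due to Farhat, P\'erice and Petrat \cite{FPP}. It concerns bosons with hopping of size $1/d$, for which the mean field is a complex number and has no memory. Solvability of an approximate form of the equilibrium DMFT equations was studied in \cite{CKP}.

The difficulty is that the hopping amplitudes in \eqref{H} have $\ell^2$-norm $1$ but $\ell^1$-norm $\sqrt{2d}$. Lieb--Robinson bounds \cite{NSY} and the usual convergence criteria for fermionic expansions \cite{PS} involve $\ell^1$-norms, so they are not uniform in $d$. A single Feynman graph can be estimated by $\ell^2$-norms. However, there are about $(2n)!$ graphs of order $n$, against a prefactor $1/n!$, and these estimates cannot be summed.

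We avoid this summation by an idea of Finkelshtein, Kondratiev, Kutoviy and Lytvynov \cite{FKKL}, who studied the Vlasov-type scaling of a classical jump process. They let the dynamics act on sequences of observables, where its generator is two-diagonal. The main diagonal generates contractions, so its size is irrelevant. The growth of the second diagonal is absorbed by a time-dependent weight $C/(1+BCt)$. The bounds obtained in this way are uniform in the scaling parameter, and the limit may be taken one component at a time.

In our case the components are polynomials of a given degree in the fields, with the operator norm. All of the hopping, and hence all dependence on $d$, is placed on the main diagonal. The interaction raises the degree $m$ by two, and its norm is at most $m$ by Bernstein's inequality. A commutator bound of this kind for spin systems, and its iteration in time, appear in Kuwahara's paper \cite{Ku}, where the whole Hamiltonian is subject to an $\ell^1$-condition.

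Section~2 introduces the model, with a general dispersion relation, and the DMFT equation. In Section~3 we construct the dynamics (Theorem~\ref{th-ev}) and prove that it is analytic in $U$ near the real axis, with bounds independent of the dimension and of the hopping (Theorem~\ref{th-an}). Section~4 treats the limit $d\to\infty$. Our main result, Theorem~\ref{th-main}, states that the DMFT equation has a global solution which approximates the local correlation functions and the momentum-resolved Green function of the lattice. This solution is unique (Proposition~\ref{uniq}). For nearest-neighbour hopping and quasi-free product initial states, we obtain the optimal rate $1/d$ (Theorem~\ref{th-rate}).

No smallness of the coupling or of the time is required. On the other hand, our initial states are quasi-free, as in an interaction quench \cite{EKW}. Gibbs states of the interacting model at finite temperature are not covered.

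\section{Preliminaries}

Let $\A$ be the CAR algebra over $\ell^2(\Z^d;\C^2)$, see e.g.\ \cite{BR}. We write $c(f)=\sum_{x,\sigma}\overline{f_\sigma(x)}\,c_{x\sigma}$, so that $\|c(f)\|=\|f\|$.

Let $\M$ be the set of pairs $\la=(\eps,\gamma)$ of Hermitian $2\times2$ matrices with $0\le\gamma\le1$. A function on $\Z^d$, or on the torus $\mathbb T^d=[-\pi,\pi]^d$, is called \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. By \emph{admissible data} we mean a symmetric measurable map
\[
\mathbb T^d\ni k\mapsto\la(k)=(\eps(k),\gamma(k))\in\M
\]
with $\eps$ integrable. Its \emph{density of states} is the law $\nu$ of $\la(k)$ under the normalized Lebesgue measure. Thus
\begin{equation}\label{moment}
\int_\M|\eps|\,d\nu<\infty,
\end{equation}
where $|\cdot|$ is the operator norm of a matrix.

We regard $\eps$ and $\gamma$ as Fourier multipliers. The free dynamics $\alpha_t$ and the gauge-invariant quasi-free initial state $\omega$ are defined by
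\[
\alpha_t(c(f))=c(e^{it\eps}f),\qquad \omega\bigl(c(f')^*c(f)\bigr)=\langle f,\gamma f'\rangle.
\]
The hopping in \eqref{H} corresponds to $\eps(k)=e_d(k)\,1$, where
\begin{equation}\label{ed}
e_d(k):=-\sqrt{2/d}\,\sum_{i=1}^d\cos k_i.
\end{equation}
The dynamics $\tau_t^U$ which includes the interaction is constructed in Theorem~\ref{th-ev}.

Fix $T>0$. The \emph{contour} $\CC$ consists of the points $t^+$ and $t^-$, $t\in[0,T]$. It is ordered by $\prec$ as follows: first come the points $t^+$ with $t$ increasing, then the points $t^-$ with $t$ decreasing. We set $\int_\CC h(z)\,dz=\int_0^T(h(t^+)-h(t^-))\,dt$. The times of points $z,z'$ are denoted by $t,t'$.

Let $\psi(a)=\psi_\sigma(z)$ and $\bar\psi(a)=\bar\psi_\sigma(z)$, $a=(z,\sigma)$, be anticommuting symbols. A \emph{monomial of degree $2p$} is a product
\begin{equation}\label{mono}
X=\bar\psi(b_1)\psi(a_1)\dotsm\bar\psi(b_p)\psi(a_p).
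\end{equation}
To define the local correlation function $\langle X\rangle_\lat$, we reorder $X$, keeping track of the sign, so that later contour points stand to the left, and $\bar\psi$ stands to the left of $\psi$ at equal points. We then replace $\psi_\sigma(z)$ by $\tau^U_t(c_{0\sigma})$ and $\bar\psi_\sigma(z)$ by $\tau^U_t(c^*_{0\sigma})$, and apply $\omega$. With $\mathsf T$ denoting the same ordering, the lattice Green function is given by
\[
\langle f,\bG(z,z')f'\rangle=-i\,\omega\bigl(\mathsf T\,\tau^U_t(c(f))\,\tau^U_{t'}(c(f')^*)\bigr).
\]
It is a convolution operator, with kernel $\bG(x;z,z')$ and symbol $\widehat\bG(k;z,z')$.

Let $\K$ be the space of $2\times2$ matrix kernels on $\CC$ of the form
\[
Y(z,z')=\begin{cases}Y^>(t,t'),&z\succ z',\\ Y^<(t,t'),&z\preceq z',\end{cases}
\]
with $Y^\gtrless$ continuous on $[0,T]^2$. It carries the supremum norm $\|\cdot\|$. Let $\K^1$ consist of those $Y$ for which $Y^\gtrless$ are Lipschitz in $t$, uniformly in $t'$. Its norm $\|Y\|_1$ is the sum of $\|Y\|$ and the Lipschitz constant.

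Kernels are multiplied as integral operators on $\CC$. Let $\Sp$ be the space of operators $s+Y$, where $Y\in\K$ and $s$ is multiplication by a continuous matrix function of $t$, with the norm $\sup|s|+\|Y\|$. We call a map between Banach spaces \emph{entire} if it is holomorphic and bounded on bounded sets.

\begin{proposition}\label{volt}
The space $\Sp$ is an algebra, $\K$ is an ideal in it, and
\begin{equation}\label{prod}
\|Y_1\dotsm Y_r\|\le\frac{(4T)^{r-1}}{(r-1)!}\,\|Y_1\|\dotsm\|Y_r\|,\qquad Y_j\in\K.
\end{equation}
Hence $Y\mapsto(1-Y)^{-1}$ is an entire map from $\K$ to $\Sp$. Moreover, $\|Y\Sigma\|_1\le C_T\|Y\|_1\|\Sigma\|$ for $Y\in\K^1$, $\Sigma\in\Sp$.
\end{proposition}

\begin{proof}
Set $Y^R=1_{\{t>t'\}}(Y^>-Y^<)$ and $Y^A=-1_{\{t<t'\}}(Y^>-Y^<)$. Splitting the contour integral at $z$ and $z'$ gives the Langreth rules
\begin{equation}\label{lang}
(YZ)^\gtrless=Y^RZ^\gtrless+Y^\gtrless Z^A,\quad (YZ)^R=Y^RZ^R,\quad (YZ)^A=Y^AZ^A,
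\end{equation}
where the products on the right are integrals over $[0,T]$. The first and last assertions follow. Furthermore,
\[
(Y_1\dotsm Y_r)^\gtrless=\sum_{j=1}^rY_1^R\dotsm Y_{j-1}^RY_j^\gtrless Y_{j+1}^A\dotsm Y_r^A.
\]
The $j$-th term is an integral over a product of two simplices, and is bounded by $\frac{(2T)^{r-1}}{(j-1)!(r-j)!}\prod_l\|Y_l\|$. Summation over $j$ gives \eqref{prod}.
\end{proof}

We now define the single-site model with a bare propagator $\GG\in\K^1$. For a monomial \eqref{mono}, let $\mathbb E_\GG X:=\det\bigl(-i\GG(a_j,b_l)\bigr)_{j,l}$. With $v:=\bar\psi_\uparrow\psi_\uparrow\bar\psi_\downarrow\psi_\downarrow$, set
\begin{equation}\label{imp}
\langle X\rangle_{\GG,U}:=\sum_{n=0}^\infty\frac{(-iU)^n}{n!}\int_{\CC^n}\mathbb E_\GG\bigl[X\,v(z_1)\dotsm v(z_n)\bigr]\,dz_1\dotsm dz_n.
\end{equation}
Let $j_\sigma:=\psi_\sigma\bar\psi_{-\sigma}\psi_{-\sigma}$ and $\bar j_\sigma:=\bar\psi_{-\sigma}\psi_{-\sigma}\bar\psi_\sigma$. Omitting the indices $\GG,U$, we put
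\begin{equation}\label{FT}
\begin{aligned}
\varrho_{\sigma\sigma'}(t)&:=\langle\bar\psi_{\sigma'}(t^+)\psi_\sigma(t^+)\rangle,&
F_{\sigma\sigma'}(z,z')&:=-iU\langle j_\sigma(z)\bar\psi_{\sigma'}(z')\rangle,\\
\Theta&:=U(\tr\varrho-\varrho)+\Theta',&
\Theta'_{\sigma\sigma'}(z,z')&:=-iU^2\langle j_\sigma(z)\bar j_{\sigma'}(z')\rangle,
\end{aligned}
\end{equation}
for $z\ne z'$. The \emph{self-energy} of the single-site model is
\begin{equation}\label{S}
S(\GG,U):=(1+F)^{-1}\Theta.
\end{equation}
By (D1) below, this agrees with the usual definition.

\begin{proposition}\label{imp-prop}
{\rm(i)} The series \eqref{imp} converges uniformly on bounded subsets of $\K^1\times\C$, and uniformly in $X$ of a given degree.

{\rm(ii)} If all times in $X$ are at most $t$, then $T$ may be replaced by $t$ in \eqref{imp}.

{\rm(iii)} The map $S\colon\K^1\times\C\to\Sp$ is entire. On each bounded subset of $\K^1\times\C$, it is Lipschitz in $\GG$ with respect to the weaker norm $\|\cdot\|$.
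\end{proposition}

\begin{proof}
(i) We use Fredholm's device of subtracting neighbouring rows. In an $r\times r$ matrix $(\GG(a_j,b_l))$, sort the rows by spin and then by contour order. From each row subtract the preceding one of the same spin, if there is one. The total variation of $z\mapsto\GG_{\sigma\sigma'}(z,z')$ along $\CC$ is at most $(2+2T)\|\GG\|_1$. So each column of the new matrix has $\ell^1$-norm at most $(6+4T)\|\GG\|_1$, and
\begin{equation}\label{det}
\bigl|\det(\GG(a_j,b_l))\bigr|\le\bigl((6+4T)\|\GG\|_1\bigr)^r.
\end{equation}
In \eqref{imp} we have $r=p+2n$, which proves (i).

(ii) Suppose that the time $s$ of a point $z_l$ exceeds the times of all other points in the integrand. Replacing $s^+$ by $s^-$ does not change the order of $z_l$ relative to these points. Hence it does not change the determinant, and the two contributions cancel.

(iii) Consider $F(z,z')$ for $t>t'$. By (ii), we may restrict the $z_l$ to times less than $t$, and then the branch of $z$ is immaterial. The case $t<t'$ is similar. Therefore $F(z,z')$ equals $F(t^-,t'^+)$ if $z\succ z'$, and $F(t^+,t'^-)$ if $z\prec z'$. These functions are continuous by dominated convergence. The same holds for $\Theta'$, and $\varrho$ is continuous as well. So $F\in\K$ and $\Theta\in\Sp$, and $S$ is entire by (i) and Proposition~\ref{volt}.

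Applying \eqref{det} to the cofactors, we see that the derivative of the determinant in a direction $Y$ is bounded by $r^2\bigl((6+4T)\|\GG\|_1\bigr)^{r-1}\|Y\|$. This gives the Lipschitz bound for $F$ and $\Theta$, hence for $S$.
\end{proof}

For $U=0$ we have $\widehat\bG(k)=g_{\la(k)}$, where
\begin{equation}\label{g}
g_\la^>(t,t')=-ie^{-it\eps}(1-\gamma)e^{it'\eps},\qquad g_\la^<(t,t')=ie^{-it\eps}\gamma\, e^{it'\eps}.
\end{equation}
Note that $\|g_\la\|\le1$ and $\|g_\la\|_1\le1+|\eps|$. Given a probability measure $\nu$ on $\M$ satisfying \eqref{moment}, and $\Sigma\in\Sp$, we set
\begin{equation}\label{GG}
G_\la:=g_\la(1-\Sigma g_\la)^{-1},\qquad G:=\int_\M G_\la\,d\nu(\la),\qquad \GG[\Sigma]:=G(1+\Sigma G)^{-1}.
\end{equation}
By Proposition~\ref{volt}, $\Sigma\mapsto\GG[\Sigma]$ is an entire map from $\Sp$ to $\K^1$. The \emph{DMFT equation} is
\begin{equation}\label{dmft}
\Sigma=S(\GG[\Sigma],U).
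\end{equation}
It says that a lattice with a momentum-independent self-energy and a single site in a bath have the same self-energy and the same local Green function \cite{GKKR,Aoki}.

Finally, we recall the skeleton expansion, see \cite{LW} and \cite[Chapters 10, 11]{SvL}. We use it only as a set of identities between formal power series in $U$.

Expanding the determinants in \eqref{imp} gives a sum of graphs with four-valent vertices. Only graphs in which every vertex is connected to an external point contribute. The lattice correlation functions have the same expansion, with an additional sum of each vertex over $\Z^d$. These sums converge absolutely if $\eps$ and $\gamma$ are smooth. In either setting, let $G_0$ be the bare propagator, $G_*$ the full two-point function, and $\Sigma_*$ the sum of the one-particle irreducible graphs. Then the following holds.
\begin{itemize}
\item[(D1)] $G_*=G_0+G_0\Sigma_*G_*$. For a single site, $F=\Sigma_*G_*$ and $\Theta=\Sigma_*+\Sigma_*G_*\Sigma_*$, so that $\Sigma_*=S(G_0,U)$.
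\item[(D2)] $\Sigma_*$ is the sum of the on-site term $U(\tr\varrho-\varrho)$, where $i\varrho$ is the value of $G_*$ at coinciding points, and of the skeleton graphs with at least two vertices and with lines $G_*$. A skeleton graph is a one-particle irreducible graph without self-energy insertions.
\item[(D3)] The correlation function of $X$ is the sum of the graphs without self-energy insertions, with lines $G_*$.
\end{itemize}
The graphs and their numerical factors are the same in both settings.

All edge cuts in a graph with even degrees are even, and cuts with two edges are excluded by the irreducibility conditions. Hence a graph in (D2) becomes $4$-edge-connected when its two external legs are joined into an edge. So does a graph in (D3) when all its external points are merged into one vertex.

\section{Evolution of observables}

In this section the only property of $\eps$ that we use is self-adjointness.

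For $m\ge0$, let $\PP_m\subset\A$ be the closed linear span of the products of at most $m$ operators $c_{x\sigma}$, $c^*_{x\sigma}$. It contains all products of at most $m$ operators $c(f)$, $c(f)^*$. Hence $\alpha_t$ is a strongly continuous group of isometries of $\PP_m$. For a finite $\La\subset\Z^d$, we set
\[
N_\La:=\sum_{x\in\La}n_{x\uparrow}n_{x\downarrow},\qquad W_\La A:=i[N_\La,A].
\]
For $U\in\R$, let $\tau_t^{U,\La}$ be the automorphism group obtained by adding the bounded derivation $UW_\La$ to the generator of $\alpha_t$.

\begin{proposition}\label{bern}
The operator $W_\La$ maps $\PP_m$ into $\PP_{m+2}$, and
\begin{equation}\label{West}
\|W_\La A\|\le m\|A\|,\qquad A\in\PP_m.
\end{equation}
As $\La\nearrow\Z^d$, it converges strongly on $\PP_m$ to an operator $W$ with the same properties.
\end{proposition}

\begin{proof}
For $x\in\La$,
\[
e^{isN_\La}c_{x\sigma}e^{-isN_\La}=c_{x\sigma}\bigl(1+(e^{-is}-1)n_{x,-\sigma}\bigr).
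\]
In particular, $W_\La c_{x\sigma}=-ic_{x\sigma}n_{x,-\sigma}$. Since $W_\La$ is a derivation, it raises the degree by at most two.

Let $A$ be a finite linear combination of products of at most $m$ generators. By the formula above, $h(s):=e^{isN_\La}Ae^{-isN_\La}$ is a trigonometric polynomial of degree at most $m$, and $\|h(s)\|=\|A\|$ for real $s$. Bernstein's inequality states that $\sup|u'|\le m\sup|u|$ for a scalar trigonometric polynomial $u$ of degree at most $m$. Applying it to $\varphi\circ h$, $\varphi\in\A^*$, we get $\|h'(0)\|\le m\|A\|$, which is \eqref{West}. Such $A$ are dense in $\PP_m$, and for them $W_\La A$ does not depend on $\La$ once $\La$ is large.
\end{proof}

Following \cite{FKKL}, we consider sequences $Q=(Q^{(m)})_{m\ge0}$, $Q^{(m)}\in\PP_m$. For $C>0$, let $\LL_C$ be the Banach space of those with
\[
\|Q\|_{\LL_C}:=\sum_{m=0}^\infty C^{m/2}\|Q^{(m)}\|<\infty.
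\]
For $C\ge1$, the map $KQ:=\sum_mQ^{(m)}$ is a contraction from $\LL_C$ to $\A$.

On sequences the generator is two-diagonal: the generator of $\alpha_t$ stands on the main diagonal, and $UW$ sends the $m$-th component to the $(m+2)$-th. The evolution equation is therefore solved recursively. We set
\[
D_0(t):=\alpha_t,\qquad D_n(t):=\int_0^t\alpha_{t-s}WD_{n-1}(s)\,ds,
\]
so that $D_n(t)\colon\PP_m\to\PP_{m+2n}$, and
\[
(E(t)Q)^{(m)}:=\sum_{0\le n\le m/2}U^nD_n(t)Q^{(m-2n)}.
\]

\begin{theorem}\label{th-ev}
{\rm(i)} For $U\in\C$, $t\in\R$ and $C>0$, the operator $E(t)$ is a contraction from $\LL_C$ to $\LL_{\rho(t,C)}$, where
\[
\rho(t,C):=\frac{C}{1+2C|Ut|}.
\]

{\rm(ii)} For $U\in\R$, the limit $\tau_t^UA:=\lim_{\La\nearrow\Z^d}\tau_t^{U,\La}A$ exists for all $A\in\A$, $t\in\R$, and defines a group of automorphisms. Moreover,
\begin{equation}\label{dyson}
\tau_t^UA=\sum_{n=0}^\infty U^nD_n(t)A,\qquad A\in\PP_m,\quad 2|Ut|<1.
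\end{equation}
\end{theorem}

\begin{proof}
By \eqref{West} and induction, for $A\in\PP_m$,
\begin{equation}\label{Dn}
\|D_n(t)A\|\le\frac{|t|^n}{n!}\,m(m+2)\dotsm(m+2n-2)\,\|A\|.
\end{equation}
By the binomial series, with $\rho=\rho(t,C)$,
\begin{equation}\label{binom}
\sum_{n=0}^\infty\rho^{m/2+n}\|U^nD_n(t)A\|\le\Bigl(\frac{\rho}{1-2\rho|Ut|}\Bigr)^{m/2}\|A\|=C^{m/2}\|A\|.
\end{equation}
This proves (i).

The group $\tau_t^{U,\La}$ is given by the series \eqref{dyson} with $W_\La$ in place of $W$. Its terms obey \eqref{Dn} and converge as $\La\nearrow\Z^d$. So the limit exists, and \eqref{dyson} holds, if $A\in\PP_m$ and $2|Ut|<1$. Since the $\tau_t^{U,\La}$ are isometries, the convergence extends to all $A$ by density, and then to all $t$ by the group law.
\end{proof}

The series \eqref{dyson} covers only a bounded range of $Ut$. To go beyond it, we combine it with the fact that $\tau_t^U$ is isometric for real $U$.

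\begin{theorem}\label{th-an}
Let $T,R>0$. There exist a simply connected domain $\Omega$, with $(-R,R)\subset\Omega\subset\{|U|<R\}$, and a constant $M$, both depending only on $T$ and $R$, with the following property. For $A\in\PP_1$ and $t\in[0,T]$, the map $U\mapsto\tau_t^UA$ extends holomorphically to $\Omega$, and $\|\tau_t^UA\|\le M\|A\|$ there.
\end{theorem}

\begin{proof}
Let $J:=\lceil8RT\rceil$ and $s:=t/J$. Take $|U|\le R$ and $A\in\PP_m$ with $\|A\|\le1$. Since $\rho(s,4)\ge2$, formula \eqref{binom} gives $\sum_n2^n\|U^nD_n(s)A\|\le2^{m/2}$. In particular,
\begin{equation}\label{tail}
\|U^nD_n(s)A\|\le2^{-n/2},\qquad n>m.
\end{equation}
The function $h(U):=\sum_nU^nD_n(s)A$ has norm at most $2^{m/2}$ in the disc. By \eqref{dyson}, it has norm at most $1$ on the real diameter. As $\log\|h\|$ is subharmonic, the maximum principle in each half-disc yields
\begin{equation}\label{twoconst}
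\|h(U)\|\le2^{\theta(U)m/2},\qquad\theta(U):=\frac2\pi\Bigl|\arg\frac{R+U}{R-U}\Bigr|.
\end{equation}

We modify $E(s)$ by grouping its first terms. Let $\widetilde E(U)$ be the linear map on sequences which sends $A$, placed at position $m$, to the sequence with $\sum_{n\le m}U^nD_n(s)A$ at position $3m$, and with $U^nD_n(s)A$ at position $m+2n$ for each $n>m$. Suppose that $2^{\theta(U)}\le C\le1.1$. By \eqref{tail} and \eqref{twoconst}, the entry at position $3m$ has norm at most $C^{m/2}+3$. Hence the $\LL_C$-norm of the whole sequence is at most
\[
C^{3m/2}(C^{m/2}+3)+\sum_{n>m}(C^3/2)^{n/2}\le9\,C^{2m}.
\]
Thus $\widetilde E(U)$ maps $\LL_{C^4}$ into $\LL_C$ with norm at most $9$. It is holomorphic in $U$, and $K\widetilde E(U)=\tau_s^UK$ for real $U$.

Put $C_j:=1.1^{4^{1-j}}$ and $\Omega:=\{|U|<R:\ 2^{\theta(U)}<C_J\}$. This is the preimage of a sector under a M\"obius map. For $U\in\Omega$, we apply $\widetilde E(U)$ along the chain $\LL_{C_0}\to\LL_{C_1}\to\dots\to\LL_{C_J}$. With $A\in\PP_1$ placed at position $1$, the required extension is $K\widetilde E(U)^JA$, and $M=2\cdot9^J$.
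\end{proof}

\section{High-dimensional scaling}

By Theorem~\ref{th-an}, the correlation functions of a given degree, for all dimensions and all data, form a bounded family of holomorphic functions on one domain. Their limit can therefore be identified from its Taylor coefficients at $U=0$. For a single coefficient the power counting of \cite{MV,MH} applies, and we first put it in a precise form.

\begin{proposition}\label{graph}
Consider a $4$-edge-connected multigraph, possibly with one edge deleted, and let $r$ be the number of remaining edges. To each of them, $e=(a,b)$, attach a symmetric function $u_e$ on $\Z^d$ with $\|u_e\|_{\ell^2}\le1$. Place one fixed vertex at the origin. Then
\[
\sum_{(x_a)\ne0}\ \prod_{e=(a,b)}|u_e(x_a-x_b)|\le\frac r{\sqrt{2d}},
\]
where the sum runs over all placements of the other vertices in $\Z^d$, except the one in which they are all at the origin.
\end{proposition}

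\begin{proof}
A point with $j\ge1$ non-zero coordinates has at least $2^j\binom dj\ge2d$ images under permutations and sign changes. Hence $|u_e(x)|\le(2d)^{-1/2}$ for $x\ne0$. The graph is connected, so in each term of the sum some edge $e_0$ joins two different sites. We fix $e_0$, bound its factor by $(2d)^{-1/2}$, and delete it.

At most two edges of the original graph have now been deleted. For every partition of the vertices into $q\ge2$ classes, at least $4q/2-2=2(q-1)$ edges therefore join different classes. By the theorem of Tutte and Nash-Williams \cite{Tu,NW}, this condition implies that there are two edge-disjoint spanning trees $\mathfrak t_1$ and $\mathfrak t_2$. We bound the factors outside these trees by $1$. By the Cauchy--Schwarz inequality, the remaining sum is at most
\[
\prod_{i=1}^2\Bigl(\sum_{(x_a)}\prod_{e\in\mathfrak t_i}|u_e(x_a-x_b)|^2\Bigr)^{1/2}=\prod_{e\in\mathfrak t_1\cup\mathfrak t_2}\|u_e\|_{\ell^2}\le1.
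\]
Summation over $e_0$ completes the proof.
\end{proof}

We write $h^{[n]}$ for the coefficient of $U^n$ in a power series $h$. Since $S(\GG,0)=0$, equation \eqref{dmft} recursively determines a unique formal series $\Sigma=\sum_{n\ge1}U^n\Sigma^{[n]}$ with coefficients in $\Sp$. Let $G_\la$, $G$ and $\langle X\rangle_\nu:=\langle X\rangle_{\GG[\Sigma],U}$ be the formal series obtained from it.

\begin{proposition}\label{coef}
For all admissible data with density of states $\nu$, all monomials $X$ of degree $2p$, and all $z,z'\in\CC$,
\begin{align}
\esssup_k\bigl|\widehat\bG^{[n]}(k;z,z')-G^{[n]}_{\la(k)}(z,z')\bigr|&\le C_nd^{-1/2},\label{c1}\\
\bigl|\langle X\rangle_\lat^{[n]}-\langle X\rangle_\nu^{[n]}\bigr|&\le C_{n,p}\,d^{-1/2}.\label{c2}
\end{align}
The constants depend only on $n$, $p$ and $T$. Moreover, $\langle X\rangle^{[n]}_\nu$ is continuous in $\nu$ with respect to weak convergence.
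\end{proposition}

\begin{proof}
By \eqref{GG}, $G=\GG+\GG\Sigma G$ for $\GG=\GG[\Sigma]$. By \eqref{dmft} and (D1), the full two-point function of the single-site model solves the same equation, so it equals $G$. Thus $\Sigma$ and $\langle X\rangle_\nu$ are given by (D2) and (D3) with lines $G$, while
\begin{equation}\label{Gla}
G_\la=g_\la+g_\la\Sigma G_\la,\qquad G=\int G_\la\,d\nu.
\end{equation}
By induction, each coefficient of these series is a finite sum of integrals, over times and with respect to a power of $\nu$, of products of entries of $g_{\la_1},g_{\la_2},\dots$. These entries are continuous in $\la_j$ and bounded by $1$. So the coefficients are bounded uniformly in $\nu$ and $\la$, and depend continuously on them.

Assume first that $\eps$ and $\gamma$ are smooth. By the proof of Theorem~\ref{th-ev}, the lattice coefficients are the limits of those with the interaction restricted to $\La$. They are therefore given by the absolutely convergent graph sums of Section~2. Let $\bS$ be the lattice self-energy. We prove \eqref{c1} by induction on $n$, together with
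\begin{equation}\label{c3}
\sup_{z,z'}\sum_x\bigl|\bS^{[n]}(x;z,z')-\delta_{x0}\Sigma^{[n]}(z,z')\bigr|\le C_nd^{-1/2}.
\end{equation}
Here the multiplication part and the kernel part are estimated separately, the latter for $z\ne z'$. For $n=0$ both differences vanish.

Suppose that \eqref{c1} holds for all orders $j<n$. By Parseval's identity, the entries of $\bG^{[j]}(\,\cdot\,;z,z')$ have $\ell^2$-norms bounded in terms of $j$ and $T$. They are symmetric functions. Integrating \eqref{c1} over $k$ gives
\begin{equation}\label{c4}
\bG^{[j]}(0;z,z')=G^{[j]}(z,z')+O(d^{-1/2}).
\end{equation}
By (D2), $\bS^{[n]}$ is a finite sum of graphs whose lines are $\bG^{[j]}$, $j<n$. For fixed times and spins, Proposition~\ref{graph} shows that the placements in which the vertices are not all at one site contribute $O(d^{-1/2})$ to the sum over $x$. By \eqref{c4}, the remaining placement gives $\delta_{x0}\Sigma^{[n]}$ up to $O(d^{-1/2})$. This proves \eqref{c3}.

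Consequently $\widehat\bS^{[j]}(k)=\Sigma^{[j]}+O(d^{-1/2})$ for $j\le n$, uniformly in $k$. Comparing the lattice equation $\widehat\bG(k)=g_{\la(k)}+g_{\la(k)}\widehat\bS(k)\widehat\bG(k)$ with \eqref{Gla}, we obtain \eqref{c1} at order $n$. Estimate \eqref{c2} follows in the same way from (D3), Proposition~\ref{graph} and \eqref{c4}, with the merged external vertex at the origin.

For general data, we replace $\eps$ and $\gamma$ by their Fej\'er means. These are smooth admissible data which converge in $L^1$. Then $\alpha_t$ converges strongly on $\A$, hence so does $D_n(t)$ on $\PP_1$, and $\omega$ converges pointwise. So $\langle X\rangle_\lat^{[n]}$ and $\langle f,\bG^{[n]}f'\rangle$ converge. The densities of states converge weakly. Both estimates pass to the limit, \eqref{c1} being a bound on an operator norm.
\end{proof}

\begin{theorem}\label{th-main}
Let $T>0$ and $U\in\R$. For each probability measure $\nu$ on $\M$ satisfying \eqref{moment}, equation \eqref{dmft} has a solution $\Sigma\in\Sp$ with the following properties.

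{\rm(i)} For each $p$ there exist numbers $\delta_d\to0$, depending only on $T$, $U$, $p$ and $d$, such that
\begin{gather*}
\bigl|\langle X\rangle_\lat-\langle X\rangle_{\GG[\Sigma],U}\bigr|\le\delta_d,\\
\esssup_k\bigl|\widehat\bG(k;z,z')-G_{\la(k)}(z,z')\bigr|\le\delta_d
\end{gather*}
for all admissible data on $\mathbb T^d$ with density of states $\nu$, all monomials $X$ of degree $2p$, and all $z,z'\in\CC$. Here $G_\la$ is given by \eqref{GG}.

{\rm(ii)} $\langle X\rangle_{\GG[\Sigma],U}$ is continuous in $\nu$ with respect to weak convergence.
\end{theorem}

\begin{proof}
Fix $R>|U|$, and take $\Omega$ and $M$ from Theorem~\ref{th-an}. Let $\zeta$ be a conformal map of $\Omega$ onto the unit disc with $\zeta(0)=0$. Any bounded holomorphic function $h$ on $\Omega$ has the expansion
\begin{equation}\label{conf}
h=\sum_{m=0}^\infty b_m\zeta^m,\qquad |b_m|\le\sup_\Omega|h|,\qquad b_m=\sum_{n=0}^m\beta_{mn}h^{[n]}.
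\end{equation}
Here $\beta_{mn}$ is the $m$-th Taylor coefficient of the $n$-th power of the inverse map, so $|\beta_{mn}|\le R^n$. In particular, for any $N$,
\begin{equation}\label{compare}
|h(U)|\le N\sum_{n<N}R^n|h^{[n]}|+\frac{|\zeta(U)|^N}{1-|\zeta(U)|}\sup_\Omega|h|.
\end{equation}
Applying Theorem~\ref{th-an} to each factor, we extend $\langle X\rangle_\lat$ holomorphically to $\Omega$, with the bound $M^{2p}$. Likewise $\langle f,\bG(z,z')f'\rangle$ extends, with the bound $M^2\|f\|\|f'\|$.

Any $\nu$ satisfying \eqref{moment} is the density of states of admissible data in every dimension. Indeed, the symmetric function $e_d$ has an atomless distribution, so $\nu$ is the law of a measurable function of $e_d(k)$. Along such a sequence of data, each coefficient $b_m$ of $\langle X\rangle_\lat$ converges as $d\to\infty$, by \eqref{c2}. Hence $\langle X\rangle_\lat$ converges to a holomorphic function $h_X$ on $\Omega$. We have $|h_X|\le M^{2p}$, and the Taylor series of $h_X$ is the formal series $\langle X\rangle_\nu$.

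Define $F$ and $\Theta$ on $\Omega$ by \eqref{FT}, with $h_X$ in place of $\langle X\rangle$. Their Taylor coefficients belong to $\K$ and $\Sp$, respectively. So do their coefficients in \eqref{conf}, and these are uniformly bounded. Thus $F$ and $\Theta$ are holomorphic with values in these spaces. By Proposition~\ref{volt},
\[
\Sigma:=(1+F)^{-1}\Theta
\]
is a holomorphic map from $\Omega$ to $\Sp$, bounded in terms of $T$ and $R$ only. By \eqref{S}, its Taylor series is the formal solution of \eqref{dmft}.

By Proposition~\ref{imp-prop}, the functions $S(\GG[\Sigma(U)],U)$ and $\langle X\rangle_{\GG[\Sigma(U)],U}$ are holomorphic on $\Omega$. They have the same Taylor series as $\Sigma$ and $h_X$, so they coincide with them on $\Omega$. In particular, \eqref{dmft} holds.

To prove (i), we apply \eqref{compare} to $\langle X\rangle_\lat-h_X$, and to $\langle f,(\bG-G_{\la(\cdot)})(z,z')f'\rangle$ for unit vectors $f,f'$. These functions are bounded on $\Omega$ uniformly in the data. We choose $N$ so that the second term in \eqref{compare} is small. For fixed $N$, the first term is $O(d^{-1/2})$ uniformly in the data, by Proposition~\ref{coef}.

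Assertion (ii) follows from \eqref{compare}, applied to the difference of the functions $h_X$ for two measures, and from the last statement of Proposition~\ref{coef}.
\end{proof}

\begin{proposition}\label{uniq}
For given $T$, $U$ and $\nu$, equation \eqref{dmft} has only one solution in $\Sp$. The solutions for different $T$ are restrictions of each other.
\end{proposition}

\begin{proof}
By \eqref{lang} and Proposition~\ref{imp-prop}(ii), the maps $\GG[\,\cdot\,]$ and $S$ commute with the restriction to times at most $t$. So the second assertion follows from the first.

Let $\Sigma$, $\Sigma'$ be two solutions, and let $\|\cdot\|_{(t)}$ be the norm of the restriction to times at most $t$. Below, $C$ may depend on the two solutions but not on $t\le T$. By Proposition~\ref{imp-prop}(iii),
\[
\|\Sigma-\Sigma'\|_{(t)}\le C\|\GG-\GG'\|_{(t)}.
\]
From \eqref{GG} we get
\begin{gather*}
G-G'=\int G_\la(\Sigma-\Sigma')G'_\la\,d\nu,\\
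\GG-\GG'=(1+G\Sigma)^{-1}\bigl[G-G'-G(\Sigma-\Sigma')G'\bigr](1+\Sigma'G')^{-1}.
\end{gather*}
By \eqref{prod}, $G_\la$ and $G'_\la$ are bounded uniformly in $\la$. The kernel part of $\Sigma-\Sigma'$ at times $s,s'$ is bounded by $\|\Sigma-\Sigma'\|_{(\max\{s,s'\})}$, and its multiplication part at time $s$ by $\|\Sigma-\Sigma'\|_{(s)}$. In both formulas $\Sigma-\Sigma'$ stands between two kernels, so these times are integrated. Therefore
\[
\|\Sigma-\Sigma'\|_{(t)}\le C\int_0^t\|\Sigma-\Sigma'\|_{(s)}\,ds,
\]
and $\Sigma=\Sigma'$ by Gronwall's lemma.
\end{proof}

The bound of Theorem~\ref{th-an} holds in every dimension, not only in large ones. This allows us to obtain a rate by the polynomial method, in the form used for random matrices by Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}.

\begin{theorem}\label{th-rate}
Let $(B,\gamma)\in\M$, and let $\la(k)=(e_d(k)B,\gamma)$. Let $\Sigma$ solve \eqref{dmft} for the law $\nu$ of $(\xi B,\gamma)$, where $\xi$ is a standard Gaussian variable. Then, for all $d$ and all monomials $X$ of degree $2p$,
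\[
\bigl|\langle X\rangle_\lat-\langle X\rangle_{\GG[\Sigma],U}\bigr|\le\frac Cd,
\]
where $C$ depends only on $T$, $U$, $p$ and $|B|$.
\end{theorem}

\begin{proof}
Let $b_m(d)$ be the coefficients \eqref{conf} of $\langle X\rangle_\lat$, and $b_m(\infty)$ those of $\langle X\rangle_{\GG[\Sigma],U}$. They are bounded by $M':=M^{2p}$. By the central limit theorem and Proposition~\ref{coef}, $b_m(d)\to b_m(\infty)$. Since $|\zeta(U)|<1$, it suffices to show that
\begin{equation}\label{bm}
|b_m(d)-b_m(\infty)|\le C(m+1)^8/d.
\end{equation}

We first extend $b_m$ to a holomorphic function of $1/d$. Diagonalizing $B$ in \eqref{g}, we write each entry of $g_{\la(k)}(z,z')$ as a linear combination of four functions $e^{-iae_d(k)}$, $|a|\le2T|B|$. The coefficients have modulus at most $1$, and neither they nor $a$ depend on $d$. The inverse Fourier transform of $e^{-iae_d}$ is $\prod_{i=1}^du(a/\sqrt d,x_i)$, where
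\[
u(a,x):=\frac1{2\pi}\int_{-\pi}^\pi e^{i\sqrt2a\cos k+ikx}\,dk.
\]
For complex $a$,
\begin{equation}\label{u}
\sum_{x\in\Z}|u(a,x)-\delta_{x0}|\le e^{\sqrt2|a|}-1,\qquad u(-a,x)=(-1)^xu(a,x).
\end{equation}

The coefficient $\langle X\rangle_\lat^{[n]}$ is a time integral of a sum of at most $4^rr!$ graphs with $r=2n+p$ such lines, in which every vertex is connected to the origin. The lattice sum of each graph factorizes over the $d$ axes. It equals $\varphi(d^{-1/2})^d$, where $\varphi(y)$ is the corresponding sum over $\Z$ with lines $u(a_ey,\cdot)$.

A placement of the vertices is determined by the increments along the lines. So \eqref{u} shows that $\varphi$ is entire and $|\varphi(y)-1|\le e^{Cr|y|}-1$. All internal vertices have degree four, so the sum of the increments is even, and $\varphi$ is an even function. Put $w=y^2$. For a suitable $c>0$, we have $|\varphi-1|\le1/2$ when $|w|\le c/r^2$. By the maximum principle, $|w^{-1}\log\varphi|\le r^2/c$ in this disc. For $d\ge r^2/c$, the lattice sum is the value of $\exp(w^{-1}\log\varphi)$ at $w=1/d$.

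Summing over the graphs and using \eqref{conf}, we obtain a function $f$, holomorphic for $|w|\le w_0$, such that
\[
|f|\le2^N,\qquad f(1/d)=b_m(d)\quad\text{for }d\ge1/w_0.
\]
Here $N$ is a positive integer, and both $N$ and $1/w_0$ are at most $C(m+1)^2$. Clearly $f(0)=b_m(\infty)$.

Let $P$ be the Taylor polynomial of $f$ of degree $N$. By Cauchy's estimates,
\[
|f(w)-P(w)|\le2w/w_0\le1,\qquad 0\le w\le w_0/2.
\]
Let $D$ be the least integer with $D\ge\max\{2/w_0,4N^2\}$, and let $I:=[0,1/D]$. Markov's inequality for polynomials gives $\max_I|P'|\le2N^2D\max_I|P|$. Each point of $I$ lies within $D^{-2}$ of a point $1/d$, $d\ge D$, at which $|P|\le M'+1$. Hence
\[
\max_I|P|\le M'+1+\tfrac12\max_I|P|,
\]
and so $\max_I|P'|\le4N^2D(M'+1)$. This proves \eqref{bm} for $d\ge D$. For $d<D$, it follows from $|b_m(d)-b_m(\infty)|\le2M'\le2M'D/d$.
\end{proof}

\begin{remark}
The order $1/d$ cannot be improved. Indeed, for $U=0$, $B=1$, $\gamma=0$,
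\[
i\,\bG(0;t^-,0^+)=u(t/\sqrt d,0)^d=e^{-t^2/2}\Bigl(1-\frac{t^4}{16d}+O(d^{-2})\Bigr).
\]
\end{remark}

\begin{example}
Consider the Hamiltonian \eqref{H}, and let $\xi$ be a standard Gaussian variable.

In an interaction quench, the initial state is a Fermi sea or a thermal state of the free model. Thus $\gamma(k)=\phi(e_d(k))\,1$, where $\phi$ is a step function or a Fermi--Dirac function. The density of states converges weakly to the law of $(\xi\,1,\phi(\xi)\,1)$. By Theorem~\ref{th-main}, for every $U$ and $T$, all the functions $\langle X\rangle_\lat$ converge to those of DMFT with the Gaussian density of states. This includes the double occupancy $\omega(\tau_t^U(n_{0\uparrow}n_{0\downarrow}))$.

In the N\'eel state, each even site carries one particle with spin $\uparrow$, and each odd site one particle with spin $\downarrow$. Exchanging the spin labels on the odd sites leaves the interaction and the observables at the origin unchanged, and gives the admissible data
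\[
\eps(k)=e_d(k)\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\gamma=\begin{pmatrix}1&0\\0&0\end{pmatrix}.
\]
By Theorem~\ref{th-rate}, the staggered magnetization $\omega(\tau_t^U(n_{0\uparrow}-n_{0\downarrow}))$ differs from its DMFT value by $O(1/d)$, uniformly on bounded time intervals.
\end{example}

\end{document}
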